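# Tight Bounds for First-Order Minimization of Smooth Strongly Convex Functions in Every Dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study how fast a first-order method can minimize a smooth strongly convex function on $\mathbb R^d$ when $d$ is fixed and the number of iterations is unrestricted. For every deterministic method and every condition number $\kappa>1$, we construct a single function on which the root-convergence factor is at least $(1-1/\sqrt\kappa)(16+2d/\sqrt\kappa)^{-1/d}$. The Triple Momentum method is therefore optimal, including its leading constant, as soon as $d\gg\sqrt\kappa$. We also determine the oracle complexity, up to an absolute constant, for every dimension, accuracy and $\kappa\in[2,\infty]$, for both deterministic and randomized methods. This closes the logarithmic gap left by Nemirovsky and Yudin. The matching upper bound uses a new method that couples momentum with cutting planes.

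## I. INTRODUCTION

Our subject is the problem
$$\underset{x\in\mathbb R^d}{\text{minimize}}\ f(x),$$
where $f$ is accessed through its values and gradients. Let $\mathcal S^1_{m,L}$ be the class of $m$-strongly convex functions with $L$-Lipschitz gradient, let $\mathcal S^2_{m,L}=\mathcal S^1_{m,L}\cap C^2$, and let $\kappa=L/m$.

Van Scoy and Lessard [1] compare such classes by their *minimax rate*, the best root-convergence factor that a method can guarantee. Their benchmark on $\mathcal S^1_{m,L}$ is the rate $\rho_{\rm TM}=1-1/\sqrt\kappa$ of the Triple Momentum (TM) method [2]. Their C2M method improves this to $1-\sqrt{2/\kappa}$ on each function in $\mathcal S^2_{m,L}$ when $\kappa$ is large, and they ask for lower bounds on that class.

A root-convergence factor describes one function on one space $\mathbb R^d$ as the iteration count $k$ tends to infinity. In that regime, even the order of magnitude of the minimax rate on $\mathcal S^1_{m,L}$ has, to our knowledge, remained open.

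*a) Upper bounds:* Accelerated methods reach accuracy $\varepsilon$ in $O(\sqrt\kappa\log\frac1\varepsilon)$ queries. The center-of-gravity method of Levin and Newman needs $O(d\log\frac1\varepsilon)$, since its error is $O((1-1/e)^{k/d})$ [3, Thm. 2.1].

*b) Lower bounds:* Drori and Taylor [4] match the rate of TM for deterministic methods, but need dimension $2k+1$. Bounds based on quadratics also stop at about $d$ queries, when the function is known exactly. For $k\gg d$, the best bound we know is that of Nemirovsky and Yudin [5, §7.2]: deterministic methods need on the order of
$$\frac{\min\{d,\sqrt\kappa\}}{\log\min\{d,\sqrt\kappa\}}\,\log\frac1\varepsilon$$
queries. This is still the bound used in recent work [6]. Randomized lower bounds are known when the dimension grows with the horizon [7], and for at most order $d$ queries on quadratics [8]. The single-function asymptotic bounds of [9] for deterministic oracles use infinite-dimensional spaces.

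We prove that the minimax rate on $\mathbb R^d$ is at least $\rho_{\rm TM}(16+2d/\sqrt\kappa)^{-1/d}$. This removes the logarithm and recovers the exact constant of TM when $d\gg\sqrt\kappa$. The same bound holds on $\mathcal S^2_{m,L}$ for guarantees that are uniform over the class. We then determine the oracle complexity for all parameter values, with or without randomization.

Several ingredients come from earlier work. Each stage of our deterministic construction is modeled on the chain in [4]. Nested cubes are the classical device for nonsmooth lower bounds [5], and were used against randomized methods in [10]. Smoothed maxima of adaptively chosen coordinates appear in [11]. Our algorithm borrows linear coupling from [12], and acceleration was combined with cutting-plane ideas in [13]. The main new steps are a selection rule that is exact under smoothing and a cheap way to reuse coordinates.

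Section II states the results and Section III proves them. Section IV evaluates the bound numerically, and Section V lists what remains open.

## II. MAIN RESULT

### A. Algorithm Form

Throughout, $f$ has a minimizer $x_\star$ with $\|x_\star\|\le R$, and $f_\star=f(x_\star)$. A *deterministic method* produces queries $x_1,x_2,\dots$, where $x_k$ is an arbitrary function of $d,m,L,R$ and the answers $(f(x_i),\nabla f(x_i))$ for $i<k$. A *randomized method* also uses a random seed, and its query rules are measurable. Memory and computation are unrestricted. An output point counts as one more query, so the error after $k$ queries is
$$\varepsilon_k=\min_{i\le k}f(x_i)-f_\star .$$

For $m>0$, the root-convergence factor of the best iterate is $\limsup_k\varepsilon_k^{1/(2k)}$. The *minimax rate* $\rho^\star_d$ is the infimum, over deterministic methods, of the supremum of this factor over $f\in\mathcal S^1_{m,L}$.

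Let $N_{\rm det}(\varepsilon)$ be the least $k\ge1$ for which a deterministic method guarantees $\varepsilon_k\le\varepsilon$ on $\mathcal S^1_{m,L}$. Define $N_{\rm rand}(\varepsilon)$ likewise, requiring success with probability at least $1/2$ on each $f$. Here we allow $m=0$, that is, $\kappa=\infty$.

We use one standard upper bound. Started within distance $R$ of a minimizer, Nesterov's method uses $k$ gradients to find a point with error at most $2LR^2/k^2$ [14, Thm. 4.4].

### B. The Coupled Centroid Method

**Definition 1.** Let $\Delta=LR^2/d^2$, and let $\varphi$ be the density of $\mathcal N(0,\frac{R^2}{d}I)$. Obtain $\hat x$ from $2d$ steps of Nesterov's method. Set $u=f(\hat x)$ and $K=\mathbb R^d\times[u-\Delta,\infty)$. Then repeat the following steps.

1. Compute the centroid $(z,\bar t)$ of the measure on $K$ with density $(\xi,t)\mapsto\varphi(\xi)(u-t)_+^d$. Stop if this measure is zero.
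2. Query $x=\hat x+(z-\hat x)/d$. Put $g=\nabla f(x)$ and $u^+=f(x)-\|g\|^2/(2L)$.
3. If $u^+\le u-(u-\bar t)/d$, replace $(\hat x,u)$ by $(x-g/L,\,u^+)$. Otherwise intersect $K$ with $\{(\xi,t):g^{\mathsf T}(\xi-z)\le t-\bar t\}$.

**Proposition 1.** For $f\in\mathcal S^1_{0,L}$, after $k$ iterations,
$$f(\hat x)-f_\star\le 22\,\frac{LR^2}{d^2}\,e^{-k/(13d)}.$$
If the method stops, then $\hat x$ is optimal.

The usual volume argument needs order $d\log d$ queries just to reach the error $LR^2/d^2$. Proposition 1 avoids this delay.

### C. Main Result

**Theorem 1 (Minimax rate).** Let $d\ge1$ and $0<m<L$, and put
$$\underline\rho=\Big(1-\frac1{\sqrt\kappa}\Big)\Big(16+\frac{2d}{\sqrt\kappa}\Big)^{-1/d}.$$
For every deterministic method there is an $f\in\mathcal S^1_{m,L}$ on $\mathbb R^d$ such that
$$\varepsilon_k\ge\frac{mR^2}{1200}\,\underline\rho^{\,2k}\qquad\text{for all }k\ge1.\tag{1}$$
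Together with the upper bounds in Section I, this gives
$$\underline\rho\le\rho_d^\star\le\min\{\rho_{\rm TM},\,(1-1/e)^{1/(2d)}\}.$$

**Corollary 1 (Twice differentiable functions).** For every deterministic method and every $k$, the supremum of $\varepsilon_k$ over the $C^\infty$ functions in $\mathcal S^2_{m,L}$ is at least the right side of (1).

**Theorem 2 (Oracle complexity).** There is an absolute constant $C$ with the following property. Let $d\ge1$, $\kappa\in[2,\infty]$ and $0<\varepsilon\le LR^2$, and put $n=\min\{d,\sqrt\kappa,\sqrt{LR^2/\varepsilon}\}$. Then
$$\frac nC\,\log\frac{eLR^2}{n^2\varepsilon}\ \le\ N_{\rm rand}(\varepsilon)\ \le\ N_{\rm det}(\varepsilon)\ \le\ Cn\log\frac{eLR^2}{n^2\varepsilon}.$$

### D. Geometric Interpretation

The function in Theorem 1 is a smoothed maximum of simple pieces, built in epochs of $d$ steps. Step $j$ uses up one coordinate. It adds a piece with slope $A_j$ along that coordinate and moves the prospective minimizer by $a_j$.

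Two requirements govern these numbers. Future pieces stay hidden from past queries if $A_j-A_{j+1}\ge a_j$. Past pieces do not obstruct the minimizer if $a_j-a_{j+1}\ge A_j/\kappa$. For geometric sequences with ratio $\rho$, the product of these inequalities is $(1-\rho)^2\ge1/\kappa$. Its boundary case is the rate of TM.

At the end of an epoch, the pieces dominate a cone in the maximum norm. A new epoch fits inside this cone after shrinking by the factor $16+2d/\sqrt\kappa$, which is bounded when $d\le\sqrt\kappa$. Losing a power of $d$ here would bring back the logarithm of [5].

## III. CONVERGENCE ANALYSIS

We begin with two lemmas shared by the lower bounds. We then treat deterministic methods, randomized methods and the upper bound in turn.

### A. Smoothing and Selection

Write $\vee$ for the pointwise maximum. Fix $1<\kappa<\infty$ and put $\theta=1-1/\kappa$. For a convex Lipschitz function $h$, define
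$$\Phi_h(y)=h(y)+\tfrac12\|y\|^2+\tfrac{\kappa-1}2\|y-x\|^2,\qquad f_h(x)=\theta^{-1}\min_y\Phi_h(y).$$
The function $\Phi_h$ is $\kappa$-strongly convex, and we denote its minimizer by $y_h(x)$. For an affine function $c$, put $\mu(c)=\min_y\{c(y)+\frac12\|y\|^2\}$.

**Lemma 1.** Let $y=y_h(x)$.

(a) We have $f_h\in\mathcal S^1_{1,\kappa}$ and $\nabla f_h(x)=\kappa(x-y)$.

(b) If $h'\ge h$ is convex and Lipschitz and $h'(y)=h(y)$, then $y_{h'}(x)=y$. Moreover, $f_h$ and $f_{h'}$ have the same value and gradient at $x$.

(c) Suppose $c\le h$ is affine with gradient $-w$, and $c(w)=h(w)$. Then $w$ minimizes $f_h$, and
$$f_h(x)-f_h(w)\ \ge\ h(y)+\tfrac12\|y\|^2-\mu(c)\ \ge\ h(y)-c(y).$$

*Proof.* Completing the square gives $f_h(x)=\frac12\|x\|^2+\theta^{-1}M(\theta x)$, where $M(p)=\min_y\{h(y)+\frac\kappa2\|y-p\|^2\}$. The Moreau envelope $M$ is convex and $\kappa$-smooth, with $\nabla M(\theta x)=\kappa(\theta x-y)$. This proves (a).

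Part (b) holds because $\Phi_{h'}\ge\Phi_h$, with equality at $y$.

For (c), observe that $\theta f_h(x)\ge h(y)+\frac12\|y\|^2\ge\mu(c)\ge\theta f_h(w)$ and $\theta<1$. ∎

The next lemma compares two pieces that could be added to $H$. The one that raises the answer more nearly hides the other.

**Lemma 2.** Let $H,P,P'$ be convex and Lipschitz, with $P'-P$ being $\Lambda$-Lipschitz. Suppose $f_{H\vee P'}(x)\le f_{H\vee P}(x)$, and let $y=y_{H\vee P}(x)$. Then
$$P'(y)\le(H\vee P)(y)+\frac{\Lambda^2}{2\kappa}.$$
If also $P(y)<H(y)$, then $P'(y)\le H(y)$.

*Proof.* By the subdifferential rule for a maximum, there is a $\lambda\in[0,1]$ such that $y$ minimizes $\Phi_G$, where $G=(1-\lambda)H+\lambda P$ and $G(y)=(H\vee P)(y)$. Let $y'=y_{H\vee P'}(x)$.

If $\lambda=0$, then $\Phi_H(y')\le\Phi_{H\vee P'}(y')\le\Phi_H(y)$. Hence $y'=y$ and $P'(y)\le H(y)$. This covers the case $P(y)<H(y)$.

If $\lambda>0$, then $P(y)=(H\vee P)(y)$. Put $r=\|y'-y\|$. Since $H\vee P'\ge G+\lambda(P'-P)$,
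$$\Phi_G(y)\ge\Phi_{H\vee P'}(y')\ge\Phi_G(y)+\tfrac\kappa2r^2+\lambda\big(P'(y)-P(y)-\Lambda r\big).$$
Therefore $P'(y)-P(y)\le\Lambda r-\frac\kappa2r^2\le\Lambda^2/(2\kappa)$. ∎

### B. Deterministic Methods

By scaling, take $m=1$. Put $q=1/\sqrt\kappa$ and $\rho=1-q$.

*1) The construction.* An epoch starts from a center $w$, a scale $B>0$, and an affine function $c_0$ with gradient $-w$. The first epoch has $w=0$, $c_0=0$ and $B=B_1$. For $0\le j\le d$, set
$$D=\tfrac12B\rho^d,\qquad a_j=qB\rho^j,\qquad A_j=B\rho^j-D .$$
Then $A_{j+1}=A_j-a_j$, $A_d=D$, and $qA_j\le a_j\le2qA_j$.

Let $E_0$ be the set of the $2d$ signed coordinate vectors. At step $j=0,\dots,d-1$, choose any $e_j\in E_j$ and put $E_{j+1}=E_j\setminus\{\pm e_j\}$. With $t_j(y)=e_j^{\mathsf T}(y-w)$, define a *piece* $P_j$ and the next affine function by
$$P_j=c_j-A_jt_j+2A_{j+1}(t_j-a_j)_+,\qquad c_{j+1}=c_j-a_jt_j-q^2A_jA_{j+1}.\tag{2}$$
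With $\beta=1/(8+dq)$, the next epoch starts from
$$w'=w+\sum_{j<d}a_je_j,\qquad B'=\beta D,\qquad c_0'=c_d-\beta(2+dq)qD^2 .$$
Note that $B'=\underline\rho^{\,d}B\le B/16$. The following estimates are proved in the Appendix.

**Lemma 3.** Let $y\in\mathbb R^d$ and $r=\|y-w'\|_\infty$.

(a) We have $\max_jP_j(y)\ge c_d(y)+Dr-(2+dq)qD^2$.

(b) If $r\le qD/4$, then $\max_jP_j(y)\le c_d(y)-\frac32qD^2$.

Let $h$ be the supremum of the constant $-2qB_1^2$ and all pieces of all epochs. It is convex and Lipschitz. Parts 2 and 3 below hold for arbitrary choices of the $e_j$.

*2) The minimizer.* The scales decay geometrically. Hence the centers converge to a point $w_\infty$, and the $c_j$ converge to an affine function $c_\infty$ with gradient $-w_\infty$. The pieces also converge pointwise to $c_\infty$, so $h\ge c_\infty$.

In any epoch, $\|w_\infty-w'\|_\infty\le2qB'\le qD/4$. The first piece of the next epoch therefore satisfies
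$$P_0'(w_\infty)\ge c_0'(w_\infty)-B'qD/4\ge c_d(w_\infty)-\tfrac{33}{32}qD^2 .$$
By Lemma 3(b), it exceeds every piece of the current epoch at $w_\infty$. The very first piece is at least $-2qB_1^2$ there. Iterating and passing to the limit gives $h(w_\infty)=c_\infty(w_\infty)$. By Lemma 1(c), $x_\star=w_\infty$ minimizes $f_h$.

Choose $B_1$ so that the first displacement has length
$$qB_1\Big(\sum_{j<d}\rho^{2j}\Big)^{1/2}=\tfrac{15}{16}R.\tag{3}$$
Then $\|x_\star\|\le R$.

*3) Settled points.* After $j$ steps of an epoch, let $H$ be the maximum of $-2qB_1^2$ and all pieces built so far. Define
$$\ell_e(y)=c_j(y)-A_je^{\mathsf T}(y-w),\qquad U_j=\max_{e\in E_j\cup\{0\}}\ell_e .$$
Call $y$ *settled* if $H(y)\ge U_j(y)$. From (2), for $j<d$,
$$\ell_{e_j}\le P_j\le\ell_{e_j}\vee(\ell_{-e_j}-2A_ja_j),\tag{4}$$
$$U_{j+1}=\frac{a_j}{A_j}\,\ell_{e_j}+\frac{A_{j+1}}{A_j}\Big(\max_{e\in E_{j+1}\cup\{0\}}\ell_e-q^2A_j^2\Big).\tag{5}$$
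Thus $P_j\le U_j$ and $U_{j+1}\le U_j$. Within an epoch, a settled point stays settled and its value $H(y)$ does not change.

At the end of the epoch, a settled point satisfies $H(y)\ge c_d(y)$. Combining this inequality and Lemma 3(a) with weights $1-\beta$ and $\beta$ gives
$$H(y)\ge c_0'(y)+B'\|y-w'\|_\infty\ge U_0'(y).$$
So a settled point stays settled forever, and $h(y)=H(y)$.

Next we bound the error at settled points. Let $\alpha_0,\alpha_1,\dots$ list the numbers $a_0,\dots,a_{d-1}$ of all epochs in order. Then $\alpha_i\ge qB_1\underline\rho^{\,i}$. The function $t_j$ vanishes at the minimizer $w+\sum_{i<j}a_ie_i$ of $c_j+\frac12\|\cdot\|^2$, so $\mu(c_{j+1})\le\mu(c_j)-a_j^2/2$. Also $\mu(c_0')\le\mu(c_d)$.

Suppose $y=y_h(x)$ is settled after $k$ steps in total, when the current affine function is $c_j$. Then $h(y)+\frac12\|y\|^2\ge\mu(c_j)$, and Lemma 1(c) gives
$$f_h(x)-f_\star\ \ge\ \tfrac12\sum_{i\ge k}\alpha_i^2\ \ge\ \tfrac12\,\underline\rho^{\,2k}q^2B_1^2\sum_{j<d}\underline\rho^{\,2j}.$$
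For $j<d$ we have $(16+2dq)^{j/d}\le16e^{jq}\le16\rho^{-j}$, and hence $\underline\rho^{\,j}\ge\rho^{2j}/16$. Moreover, $\sum_{j<d}\rho^{4j}\ge\frac12\sum_{j<d}\rho^{2j}$. Using (3),
$$f_h(x)-f_\star\ge\frac{(15/16)^2}{1024}R^2\underline\rho^{\,2k}\ge\frac{R^2}{1200}\,\underline\rho^{\,2k}.\tag{6}$$

*4) Answering a query.* Given a query $x$ at step $j$, use the rule
$$e_j\in\arg\max_{e\in E_j}f_{H\vee\ell_e}(x).\tag{7}$$
Let $y=y_{H\vee\ell_{e_j}}(x)$ and $V=(H\vee\ell_{e_j})(y)$. Lemma 2 gives
$$\ell_{-e_j}(y)\le V+2q^2A_j^2,\qquad \ell_e(y)\le V+q^2A_j^2\quad(e\in E_{j+1}).$$
The second bound also holds for $e=0$, since $\ell_0=\frac12(\ell_{e_j}+\ell_{-e_j})$.

Since $a_j\ge q^2A_j$, (4) gives $P_j(y)\le V$, and (5) gives $U_{j+1}(y)\le V$. Thus $y$ is settled after this step and $h(y)=V$. By Lemma 1(b), $y=y_h(x)$, and $f_h$ has the same value and gradient at $x$ as $f_{H\vee\ell_{e_j}}$. This holds whatever the later choices are.

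*Proof of Theorem 1.* Run the method, and use one step of rule (7) to answer each query. Every answer is correct for the final function $f_h$. The points $y_h(x_1),\dots,y_h(x_k)$ are settled after $k$ steps, so (6) gives (1). ∎

*Proof of Corollary 1.* Apply Theorem 1 with parameters $m<m'<L'<L$ to obtain $f$, and fix $k$. Mollifications of $f$ have Hessians between $m'I$ and $L'I$. Their values and gradients at $x_1,\dots,x_k,x_\star$ converge to those of $f$.

Restore these finitely many values and gradients exactly by adding a combination of fixed smooth, compactly supported functions. The coefficients tend to zero with the mollification radius, so the result eventually lies in $\mathcal S^2_{m,L}$. It has the same minimizer, minimum and first $k$ answers as $f$. Finally, let $m'\to m$ and $L'\to L$. ∎

### C. Randomized Methods

Rule (7) depends on the query, so it cannot be used against a randomized method. Instead we draw the pieces in advance, and use Lemma 2 to show that each query exposes few of them.

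**Proposition 2.** There is an absolute constant $C_1\ge1$ with the following property. Let $\kappa\in[2,\infty]$ and $1\le\nu\le\min\{d,\sqrt\kappa\}$. There is a random $f\in\mathcal S^1_{m,L}$ such that, for every randomized method and every $k$, with probability at least $3/4$,
$$\varepsilon_k\ge\frac{LR^2}{\nu^2}\,e^{-C_1(1+k/\nu)}.$$

*Proof.* We may use fewer than $d$ variables, adding a known quadratic in the others. We may also use a smaller condition number, and then rescale the function so that it is $L$-smooth. Condition throughout on the seed of the method.

*1) Small $\nu$.* If $\nu<256$, use the construction of Section III-B with $d=1$, $\kappa=2$, and independent fair signs. For each query, expose signs until one satisfies (7). This determines the answer.

Each sign succeeds with conditional probability at least $1/2$, so $k$ queries take at most $2k$ steps on average. With probability at least $3/4$ they take at most $8k$ steps, and (6) proves the claim.

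*2) The construction for $\nu\ge256$.* Put $s=\lfloor\nu/32\rfloor\ge8$. Work in $\mathbb R^s$ with $m=1$ and $\kappa=1024s^2$. An epoch has a center $w$, an affine function $c$ with gradient $-w$, and a scale $a$. Initially $w=0$, $c=0$ and $a=7R/(8\sqrt s)$.

Put $A=8sa$, so that $A^2/\kappa=a^2/16$. Coordinate $i$ has $4s$ *candidates*
$$c(y)+A\,|y_i-w_i-\sigma_ia|-ja^2/2,\qquad\sigma_i\in\{\pm1\},\quad j\in\{1,\dots,2s\}.$$
The offsets $ja^2/2$ are at most $Aa/8$. For each $i$, independently draw one uniform candidate to be its *piece*. With $\sigma$ the vector of drawn signs, the next epoch has
$$w'=w+a\sigma,\qquad a'=a/8,\qquad c'(y)=c(y)-a\sigma^{\mathsf T}(y-w')+Aa/4 .$$
Let $h$ be the supremum of all pieces, and let $f=f_h$.

Every piece $P$ of a later epoch satisfies
$$|P(y)-c(y)-Aa/4|\le\tfrac A4\|y-w'\|_\infty+\tfrac{Aa}{32}.\tag{8}$$
To see this, consider the bound $|P-c|\le A(\|y-w\|_\infty+2a)$, which holds in the epoch of $P$ itself. If it holds for the primed data, then (8) follows because $sa=A/8$. In turn, (8) implies the bound for the unprimed data, so we can induct backward over epochs.

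As before, the centers converge to a point $w_\infty$, and $\|w_\infty\|\le R$. The pieces converge to an affine function $c_\infty$ with gradient $-w_\infty$. Since $\|w_\infty-w'\|_\infty\le a/7$, the current pieces are at most $c+Aa/7$ at $w_\infty$. By (8), all later pieces are larger there. Hence $h(w_\infty)=c_\infty(w_\infty)$, and Lemma 1(c) applies.

*3) Simulating a query.* A *test* asks whether a given candidate was drawn, and a positive answer is a *hit*. A candidate *remains* if it is untested and its coordinate has had no hit. A coordinate is *open* if it has had no hit and fewer than $2s$ tests.

Let $H\le h$ be the maximum of all known pieces and the constant $-Aa/8$ of the first epoch. A *round* for the query $x$ has two stages.

- Test the remaining candidates $P$ of the current epoch in decreasing order of $f_{H\vee P}(x)$, until the first hit $P^*$. Put $H_0=H\vee P^*$, $y_0=y_{H_0}(x)$ and $V=H_0(y_0)$.
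- Test all remaining candidates with $P(y_0)\ge V-3A^2/\kappa$. Let $H_1$ be the maximum of $H_0$ and the new hits, and put $y_1=y_{H_1}(x)$.

The difference of two candidates is $2A$-Lipschitz. By Lemma 2, all candidates remaining after the first stage satisfy $P(y_0)\le V+2A^2/\kappa$. The second stage thus tests values in an interval of length $5a^2/16<a^2/2$. It makes at most one test per coordinate and sign, hence at most $2s$ tests.

We claim that every candidate $P$ remaining after the round satisfies
$$P(y_1)\le H_1(y_1).\tag{9}$$
If $P^*(y_0)<V$, the last part of Lemma 2 gives $y_1=y_0$ and (9). Otherwise $P^*(y_0)=V$. Strong convexity of $\Phi_{H_0}$ and $\Phi_{H_1}$, together with $H_1\ge H_0$, gives
$$\kappa\|y_1-y_0\|^2\le\Phi_{H_1}(y_0)-\Phi_{H_0}(y_0)\le2A^2/\kappa .$$
Hence $(P-P^*)(y_1)\le(-3+2\sqrt2)A^2/\kappa<0$, which proves (9).

Suppose some coordinate is still open after the round, and put $X=H_1(y_1)-c(y_1)$. That coordinate has more than $2s$ remaining candidates, so both signs remain for some $j$. Then (9) gives $X\ge\frac78Aa$.

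Every current piece is known or remains, so also $X\ge A\|y_1-w'\|_\infty-Aa/8$. By (8), each piece $P$ of a later epoch satisfies
$$H_1(y_1)-P(y_1)\ge\tfrac34X-\tfrac5{16}Aa\ge Aa/4 .$$
Thus $h(y_1)=H_1(y_1)\ge c_\infty(y_1)+Aa/4$. By Lemma 1, the test results determine the answer at $x$. If this happens in epoch $p\ge1$, then
$$f(x)-f_\star\ge Aa/4=2sa^2\ge R^2\,64^{1-p}.\tag{10}$$

If no coordinate is open after the round, the epoch ends. We then disclose all its pieces and process the same query in the next epoch.

*4) Counting rounds.* Queries depend only on the seed, the test results and the disclosed pieces. Given this information, each unknown piece is therefore uniform among the remaining candidates of its coordinate.

Condition on the history before an epoch, and let $T$ be the number of rounds in that epoch. Each round has a hit, so $T\le s$. Call a hit *early* if its coordinate was open. Every coordinate is tested until it is no longer open, and its first $2s$ tests all miss with probability $1/2$. The epoch therefore has $s/2$ early hits on average.

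The first stage of a round has one hit. Each test in the second stage is an early hit with conditional probability at most $1/(2s)$. A round thus has at most two early hits on average, which gives $\mathbb E\,T\ge s/4$. All rounds but the last answer a query, so the epoch answers at least $s/4-1\ge s/8$ queries on average.

Let $J$ be the epoch that answers query $k$. The event $\{J\ge p\}$ is determined before epoch $p$ begins, and epochs $1,\dots,J$ answer at most $k+s$ queries. Summing over $p$ gives $\frac s8\,\mathbb EJ\le k+s$.

By Markov's inequality, $J\le32(1+k/s)$ with probability at least $3/4$. Now apply (10), multiply $f$ by $L/(1024s^2)$, and use $\nu/64\le s\le\nu$. ∎

### D. The Upper Bound

We use two classical facts. A half-space containing the centroid of a log-concave density carries at least a fraction $1/e$ of its mass [15, Lemma 5.12]. For a centered Gaussian vector $Z$, Šidák's inequality [16] states that $\Pr(|Z_i|\le b_i\text{ for all }i)\ge\prod_i\Pr(|Z_i|\le b_i)$.

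*Proof of Proposition 1.* Smoothness gives $f(\hat x)\le u$ throughout. Also, $u$ never increases and $u-f_\star\le\Delta$. Let $W_k$ be the mass of the log-concave measure after $k$ iterations, so $W_0\le\Delta^{d+1}$.

A cut removes at least a fraction $1/e$ of the mass. An update of $u$ multiplies the density on $\{t\ge\bar t\}$ by at most $(1-1/d)^d\le1/e$, and increases it nowhere. Since $1-e^{-1}(1-e^{-1})<0.77$,
$$W_k\le0.77^k\Delta^{d+1}.\tag{11}$$

Every cut leaves room around $(x_\star,f_\star)$. Indeed, $x-z=(d-1)(\hat x-x)$, so convexity gives
$$g^{\mathsf T}(x_\star-z)\le f_\star-f(x)+(d-1)(u-f(x))\le f_\star-\bar t-\frac{d\|g\|^2}{2L}.\tag{12}$$
The last step uses $d(u-u^+)<u-\bar t$, which holds whenever a cut is made.

Suppose $\delta=u-f_\star>0$ after $k$ iterations, and put $b=\sqrt{d\delta/(2L)}$. Let $S$ be the set of $v$ such that $|g^{\mathsf T}v|\le b\|g\|$ for every cut made so far. Since $b\|g\|\le\delta/4+d\|g\|^2/(2L)$, (12) shows that
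$$K\supseteq(x_\star+S)\times[f_\star+\delta/4,\ f_\star+\delta/2].$$

Write $\gamma_\tau$ for the law $\mathcal N(0,\tau^2I)$, and take $\tau=R/\sqrt d\ge b/2$. Then
$$\gamma_\tau(x_\star+S)\ge e^{-d/2}\gamma_\tau(S)\ge e^{-d/2}\Big(\frac b{2\tau}\Big)^d\gamma_{b/2}(S)\ge\Big(\frac{\delta}{8e\Delta}\Big)^{d/2}0.95^k .$$
The first inequality averages the density over $x_\star\pm v$. The second compares the two densities pointwise, and the third is Šidák's inequality. Hence
$$W_k\ge(\delta/4)^{d+1}\big(\delta/(8e\Delta)\big)^{d/2}\,0.95^k>0 .$$
In particular, the method can stop only when $\delta=0$. Comparison with (11) gives $e^{k/5}\le(22\Delta/\delta)^{5d/2}$, which implies the stated bound. ∎

### E. Iteration Complexity

*Proof of Theorem 2.* Put $Q=LR^2/\varepsilon$. Proposition 2 implies
$$N_{\rm rand}(\varepsilon)\ge\nu\Big(\frac1{C_1}\log\frac Q{\nu^2}-1\Big)\qquad\text{for }1\le\nu\le\min\{d,\sqrt\kappa\}.$$
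If $n\ge e^{C_1}$, choose $\nu=ne^{-C_1}$. This gives $N_{\rm rand}\ge\nu\big(1+C_1^{-1}\log(Q/n^2)\big)$. Otherwise $n$ is bounded by an absolute constant, and the choice $\nu=1$ together with $N_{\rm rand}\ge1$ suffices.

For the upper bound, there are three cases.

- If $n=\sqrt Q$, Nesterov's method needs $O(n)$ queries.
- If $n=\sqrt\kappa$, restart it every $\lceil4\sqrt\kappa\rceil$ steps. A run starting within distance $r$ ends with error at most $mr^2/8$, and hence within distance $r/2$. So $O(\log(eQ/n^2))$ runs suffice.
- If $n=d$, apply Proposition 1. ∎

## IV. NUMERICAL VALUES

Theorem 1 limits how much any deterministic method can save over TM as $\varepsilon\to0$. The ratio of iteration counts is at most
$$\frac{\log\underline\rho}{\log\rho_{\rm TM}}\le1+\frac{\log(16+2d/\sqrt\kappa)}{d/\sqrt\kappa}.$$
The table evaluates this bound, rounded upward.

| $d/\sqrt\kappa$ | 1 | 9 | 100 | 1000 |
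|---|---|---|---|---|
| Speedup over TM is at most | 3.90 | 1.40 | 1.054 | 1.008 |

For $\kappa=10^3$, the value used in the experiment of [1], TM is within 5.4% of optimal in every dimension $d\ge3200$.

For $d\ge9\sqrt\kappa$ we have $\underline\rho\ge1-1.4/\sqrt\kappa>1-\sqrt{2/\kappa}$. By Corollary 1, no deterministic method then attains the rate $1-\sqrt{2/\kappa}$ with a constant that is uniform over $\mathcal S^2_{m,L}$. This is consistent with [1], where the asymptotic rate is proved for each function separately. The time before the faster rate of C2M sets in cannot be bounded in terms of $d,m,L,R$.

## V. DISCUSSION

The dimension $d\asymp\sqrt\kappa$ separates two regimes at high accuracy. Below it, cutting planes are optimal up to a constant factor. Above it, momentum is optimal, even against methods with unlimited memory that run for far more than $d$ iterations. Randomization changes the complexity by at most a constant factor. The coupled centroid method is efficient in queries, and we make no claim about its arithmetic cost.

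Two finer questions remain. We have not found $\rho_d^\star$ exactly, and in particular the leading constant is unknown when $d/\sqrt\kappa$ stays bounded. Also, the sharp constant of Theorem 1 is proved only for deterministic methods. A randomized method might still gain a constant factor over TM in moderate dimension.

## APPENDIX

### A. Proof of Lemma 3

Put $v_j=t_j(y)-a_j=e_j^{\mathsf T}(y-w')$, so that $r=\max_j|v_j|$. Summing the recursion (2) gives
$$P_j(y)-c_d(y)=A_{j+1}|v_j|+\sum_{j<i<d}a_iv_i-s_j,\tag{13}$$
where $s_j=A_ja_j-\sum_{j\le i<d}(a_i^2+q^2A_iA_{i+1})$. These numbers satisfy
$$s_d=2qD^2,\qquad s_j-s_{j+1}=A_{j+1}(a_j-a_{j+1}-q^2A_j)=q^2DA_{j+1}.\tag{14}$$

(a) Let $M=\max_jP_j(y)-c_d(y)$ and $b_j=(M+s_d)/D+(d-j)q^2D$. Downward induction using (14) and $A_j=A_{j+1}+a_j$ shows that
$$A_{j+1}b_j=M+s_j+\sum_{j<i<d}a_ib_i\qquad(0\le j<d).$$
By (13), $A_{j+1}|v_j|\le M+s_j+\sum_{j<i<d}a_i|v_i|$. A second downward induction gives $|v_j|\le b_j\le b_0$. Therefore $Dr\le M+(2+dq)qD^2$.

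(b) We have $\sum_{j<i<d}a_i=A_{j+1}-D$ and $qA_i\ge a_i/2$. So (14) gives
$$s_j\ge2qD^2+\tfrac12qD(A_{j+1}-D)=\tfrac32qD^2+\tfrac12qDA_{j+1}.$$
By (13), $P_j(y)-c_d(y)\le2A_{j+1}r-s_j$. This is at most $-\frac32qD^2$ when $r\le qD/4$. ∎
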